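\documentclass[11pt]{amsart}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Lop}{\mathcal L}
\newcommand{\Ent}{\operatorname{Ent}}
\title[A scalar curvature gap]{A scalar curvature gap for\\ embedded self-shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a properly embedded self-shrinker in $\R^{n+1}$ whose scalar
curvature satisfies $R\ge-\varepsilon(n)$ is a hyperplane, a round sphere or a
generalized cylinder. The squared norm $S$ of the second fundamental form is
not assumed to be constant or bounded, and no entropy bound is imposed.
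The main estimate bounds the entropy by $17(1+\max\sqrt S)$, where the maximum
is taken over the ball of radius $\sqrt{2n}$. It also shows that any lower bound
for $R$ gives smooth compactness in every dimension. For immersed
self-shrinkers with constant $S$, we prove that one umbilic point forces the
image to lie in a hyperplane or in the round sphere.
\end{abstract}
\maketitle

\section{Introduction}
A connected hypersurface $X:M^n\to\R^{n+1}$, $n\ge2$, without boundary is a
self-shrinker if its mean curvature $H$ and unit normal $N$ satisfy
\begin{equation}\label{shrinker}
H+\langle X,N\rangle=0.
\end{equation}
Such hypersurfaces describe the blow-ups of the mean curvature flow, by the work
of Huisken \cite{Hu}. Let $h$ be the second fundamental form, $S=|h|^2$, and
let $R=H^2-S$ be the scalar curvature. We call a self-shrinker \emph{standard}
if, after an orthogonal transformation, it is one of
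\[
\R^n,\qquad S^n(\sqrt n),\qquad S^k(\sqrt k)\times\R^{n-k}\quad(1\le k\le n-1).
\]
These have constant $S$ and $R\ge0$. A basic problem is to decide which
curvature conditions single them out. The best known question of this kind is
the analogue of Chern's conjecture.

\begin{conjecture}\label{conj}
The image of a complete self-shrinker with constant $S$ is standard.
\end{conjecture}

Cheng and Ogata \cite{CO} settled the case $n=2$, and the case $n=3$ is treated
by Fu and Yang \cite{FY} and by Guan and Zhao \cite{GZ}. In general dimension,
following Cheng and Wei \cite{CW}, Cheng, Li and Wei proved the conjecture
under the lower bound $R\ge-7/5$ in \cite{CLW1} and under $R\ge-8/5$ in
\cite{CLW}. See \cite{CLW2,CLW3} for their results on positive scalar curvature
and on constant cubic trace. For nonconstant $S$, the pinching theorems of Ding
and Xin \cite{DX2} and of Li and Zhao \cite{LZ1,LZ2} give rigidity under a small
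upper bound for $S$. For example, a properly embedded self-shrinker with
$S<3/2$ is standard \cite{LZ1}. The local rigidity theorems of Colding, Ilmanen
and Minicozzi \cite{CIM} and of Guang and Zhu \cite{GuZ} require both a sign
for $H$ and a bound for the entropy.

In this paper we show that, for embedded self-shrinkers, the scalar curvature
has a gap by itself. No hypothesis on $S$, on the sign of $H$ or on the entropy
is needed. Write $B_r$ for the open ball of radius $r$ about the origin, and
$R_-=\max\{-R,0\}$.

\begin{theorem}\label{main}
For each $n\ge2$ there are $\varepsilon,\rho>0$, depending only on $n$, with the
following property. A properly embedded self-shrinker $M^n\subset\R^{n+1}$ is
standard if it satisfies one of the conditions
\[
\text{\rm(i)}\quad R\ge-\varepsilon\ \text{ on }M\cap B_\rho,\qquad\qquad
\text{\rm(ii)}\quad \int_{M\cap B_\rho}R_-^{n/2}\,d\mu\le\varepsilon .
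\]
\end{theorem}

A lower bound for $R$ bounds $S$ on compact sets, since $H^2\le|X|^2$. It does
not directly limit the number of sheets of $M$, and this is the difficulty in
the proof. We overcome it by the following estimate for the entropy $\Ent(M)$.
The constant $17$ is the same in all dimensions.

\begin{theorem}\label{entropy}
Every properly embedded self-shrinker $M^n\subset\R^{n+1}$ satisfies
\[
\Ent(M)\le17\Bigl(1+\max_{M\cap\overline B_{\sqrt{2n}}}\sqrt S\Bigr).
\]
In particular, if $c\ge0$ and $R\ge-c$ on $M\cap\overline B_{\sqrt{2n}}$, then
$\Ent(M)\le17(1+\sqrt{2n+c})$.
\end{theorem}

Thus the entropy hypothesis can be deleted from the theorem of Colding, Ilmanen
and Minicozzi, which is recalled as Theorem~\ref{CIM} below. We also obtain a
compactness theorem for an arbitrary lower bound on $R$. For surfaces,
compactness under genus and area bounds is due to Colding and Minicozzi
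\cite{CM2}; see also Ding and Xin \cite{DX1}.

\begin{theorem}\label{compact}
For every $n\ge2$ and $c\ge0$, the properly embedded self-shrinkers in
$\R^{n+1}$ with $R\ge-c$ form a compact set under locally smooth convergence
with multiplicity one.
\end{theorem}

Embeddedness cannot be dropped from these three theorems. The products of closed
Abresch--Langer curves \cite{AL} with $\R^{n-1}$ are proper, have $R=0$, and
have arbitrarily large entropy. For immersions with constant $S$ we prove the
following case of Conjecture~\ref{conj}. It holds for all $n$ and all values of
$S$, and it does not use completeness.

\begin{theorem}\label{umbilic}
If an immersed self-shrinker with constant $S$ has an umbilic point, then its
image lies in a hyperplane through the origin or in $S^n(\sqrt n)$.
\end{theorem}

We do not settle Conjecture~\ref{conj} in general. Also, the constant
$\varepsilon$ in Theorem~\ref{main} comes from a compactness argument and is not
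explicit, so that theorem does not contain the result of \cite{CLW}.

To prove Theorem~\ref{entropy}, we move the part of $M$ inside a fixed ball in
the normal direction with speed
\[
\eta=1-\frac{|X|^2}{a},\qquad a>2n.
\]
For this speed the deformation is governed by ordinary differential equations,
it fixes the boundary, and it makes $H+\langle X,N\rangle$ strictly positive.
Hence two sheets can never collide, and the Gaussian volume swept out controls
the Gaussian area of $M$. The first contact argument is modeled on the one for
parallel hypersurfaces of a compact minimal hypersurface; see Howard \cite{Ho}
and Duncan, Sire and Spruck \cite{DSS}. The choice of $\eta$ is what allows us
to use curvature information in one ball only.

\vskip3mm
\noindent{\bf Organization}.
Section 2 collects formulas and known theorems. Section 3 studies the
deformation. Section 4 contains the entropy estimate and the compactness
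theorem, and Section 5 proves Theorems~\ref{main} and~\ref{umbilic}.

\section{Preliminaries}
We identify $h$ with the shape operator, so that $dN=-dX\circ h$. Let $X^\top$
be the tangential part of $X$, and put $\Lop=\Delta-\langle X,\nabla\cdot\rangle$.
On a self-shrinker we have
\begin{equation}\label{basic}
\nabla_vX^\top=v-Hhv,\qquad \nabla H=hX^\top,\qquad
\Lop H=(1-S)H,\qquad \Lop|X|^2=2(n-|X|^2).
\end{equation}
The Gauss equation and \eqref{shrinker} give
\begin{equation}\label{gauss}
S=H^2-R\le|X|^2-R.
\end{equation}
In a frame with $h_{ij}=\lambda_i\delta_{ij}$, put
$A=\sum\lambda_i^2h_{ijk}^2$ and $B=\sum\lambda_i\lambda_jh_{ijk}^2$.
When $S$ is constant, the following pointwise identities hold
\cite{CW,CLW}:
\begin{equation}\label{constS}
\sum_{i,j,k}h_{ijk}^2=S(S-1),\qquad
\sum_{i,j,k,l}h_{ijkl}^2=S(S-1)(S-2)+3(A-2B).
\end{equation}
They are used only for Theorem~\ref{umbilic}.

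A properly immersed self-shrinker has Euclidean volume growth \cite{DX1}.
Integrating the last identity in \eqref{basic}, we get
\begin{equation}\label{moment}
\int_M(|X|^2-n)e^{-|X|^2/2}\,d\mu=0.
\end{equation}
In particular, $M$ meets $\overline B_{\sqrt n}$. The entropy is defined by
\[
\Ent(M)=\sup_{y\in\R^{n+1},\ s>0}(2\pi s)^{-n/2}\int_Me^{-|X-y|^2/(2s)}\,d\mu .
\]
For a proper self-shrinker the supremum is attained at $y=0$, $s=1$
\cite[Section 7]{CM}. Taking also $y=0$, $s=r^2$, we obtain
\begin{equation}\label{ent}
\Ent(M)=(2\pi)^{-n/2}\int_Me^{-|X|^2/2}\,d\mu,\qquad
\mu(M\cap B_r)\le e^{1/2}(2\pi)^{n/2}\Ent(M)\,r^n.
\end{equation}

We shall use the Frankel property: any two properly embedded self-shrinkers
intersect (see \cite{CCMS}). We also need the following three theorems, stated
in the normalization \eqref{shrinker}.

\begin{theorem}[Colding--Minicozzi \cite{CM}]\label{CM}
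A properly embedded self-shrinker with $H\ge0$ is standard.
\end{theorem}

\begin{theorem}[Colding--Ilmanen--Minicozzi \cite{CIM}]\label{CIM}
Given $n$, $\Lambda$ and $C$, there is $\rho_0$ such that a properly embedded
self-shrinker $M^n$ with $\Ent(M)\le\Lambda$ is standard whenever $H\ge0$ and
$|h|\le C$ on $M\cap B_{\rho_0}$.
\end{theorem}

\begin{theorem}[Brakke; see White \cite{W}]\label{Brakke}
There is $\delta(n)>0$ such that a properly embedded self-shrinker $M^n$ with
$\Ent(M)<1+\delta(n)$ is a hyperplane.
\end{theorem}

\section{Key lemmas}
Throughout this section $M$ is a properly embedded self-shrinker. It separates
$\R^{n+1}$ into two components. Let $\Omega$ be one of them, and let $N$ point
into $\Omega$. Fix $a>2n$ such that $M$ is transverse to $\partial B_{\sqrt a}$.
By Sard's theorem, almost every $a$ has this property. Put
\[
M_a=M\cap\overline B_{\sqrt a},\qquad K=1+\max_{M_a}|h|,\qquad T=\frac1{2K}\le\frac12 .
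\]
Then $M_a$ is a nonempty compact manifold, possibly disconnected and possibly
with boundary.

For $p\in M_a$, let $(X_t(p),N_t(p))$ solve
\begin{equation}\label{ode}
\partial_tX_t=\eta N_t,\qquad \partial_tN_t=\frac2a(X_t-\sigma N_t),
\qquad\text{where}\quad \eta=1-\frac{|X_t|^2}a,\quad \sigma=\langle X_t,N_t\rangle,
\end{equation}
with initial value $(X(p),N(p))$. This system preserves $|N_t|=1$, and
\begin{equation}\label{eta}
\partial_t\eta=-\frac{2\sigma}a\eta .
\end{equation}
Hence $X_t$ fixes $\partial M_a$ pointwise and maps the interior of $M_a$ into
$B_{\sqrt a}$. The solution exists for all $t$. Since $a>2n\ge4$,
\begin{equation}\label{small}
0\le\eta\le1,\qquad \frac{2|\sigma|}a\le\frac2{\sqrt a}\le1,\qquad
\frac{2\sqrt n}a\le1 .
\end{equation}
The pair $(X_{-t},-N_{-t})$ also solves \eqref{ode}. Thus statements for $t<0$
follow from those for $t>0$ by reversing the normal.

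\begin{lemma}\label{evolve}
For $|t|\le T$, the map $X_t$ is an immersion with unit normal $N_t$, and its
second fundamental form satisfies $|h|\le2K-1$. Let $H$ and $d\mu_t$ be its mean
curvature and area element, and put $\phi=H+\sigma$. Then
\begin{equation}\label{phibound}
0<\phi\le\frac{16}3K^2t\qquad(0<t\le T),
\end{equation}
and
\begin{equation}\label{jac}
\eta(X_t)\,e^{-|X_t|^2/2}\,d\mu_t\ge e^{-7/6}\,\eta(X)\,e^{-|X|^2/2}\,d\mu
\qquad(|t|\le T).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $t\ge0$. Consider the one-form $\theta=\langle dX_t,N_t\rangle$.
Since $d\eta=-\frac2a\langle X_t,dX_t\rangle$,
\[
\partial_t\theta=d\eta+\frac2a\bigl(\langle X_t,dX_t\rangle-\sigma\theta\bigr)
=-\frac{2\sigma}a\theta .
\]
So $\theta=0$ for all $t$. As long as $X_t$ is an immersion, it therefore moves
in the direction of its unit normal $N_t$ with speed $\eta$. The Hessian of
$|X_t|^2$ on the hypersurface is $2(I+\sigma h)$. The usual variation formulas
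for the metric and for the shape operator give
\begin{equation}\label{riccati}
\partial_tg_{ij}=-2\eta h_{ij},\qquad
\partial_th=\nabla^2\eta+\eta h^2=\eta h^2-\frac2a(I+\sigma h).
\end{equation}
By \eqref{small}, $|\partial_th|\le|h|^2+1+|h|\le(1+|h|)^2$. Since
$|h|^2=\operatorname{tr}h^2$, comparison of ordinary differential equations
yields
\[
1+|h|\le\frac K{1-Kt}\le2K\qquad(t\le T).
\]
By the first equation in \eqref{riccati}, the metric cannot degenerate while
this bound holds. Hence $X_t$ is an immersion on all of $[0,T]$.

From \eqref{riccati} and \eqref{ode},
\[
\partial_tH=\eta S-\frac2a(n+\sigma H),\qquad
\partial_t\sigma=\eta+\frac2a(|X_t|^2-\sigma^2).
\]
Adding these equations, we obtain
\begin{equation}\label{phi}
\partial_t\phi+\frac{2\sigma}a\phi=\eta S+\Bigl(1-\frac{2n}a\Bigr)+\frac{|X_t|^2}a .
\end{equation}
At $t=0$ we have $\phi=0$ by \eqref{shrinker}. The right side of \eqref{phi} is
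positive because $a>2n$. Thus $\phi>0$ for $t>0$. The right side is also at most
$(2K-1)^2+2\le4K^2$, so $\partial_t\phi\le\phi+4K^2$. It follows that
$\phi\le4K^2(e^t-1)$. Since $e^t-1\le4t/3$ on $[0,1/2]$, this proves
\eqref{phibound}.

Finally, $\partial_td\mu_t=-\eta H\,d\mu_t$ and \eqref{eta} give
\[
\partial_t\bigl(\eta e^{-|X_t|^2/2}d\mu_t\bigr)
=-\Bigl(\frac{2\sigma}a+\eta\phi\Bigr)\eta e^{-|X_t|^2/2}d\mu_t .
\]
By \eqref{small} and \eqref{phibound}, the integral over $[0,t]$ of the
expression in parentheses is at most
$T+\frac83K^2T^2\le\frac12+\frac23=\frac76$. This proves \eqref{jac}.
\end{proof}

\begin{lemma}\label{embed}
For $|t|\le T$, the map $X_t:M_a\to\overline B_{\sqrt a}$ is an embedding.
\end{lemma}

\begin{proof}
Again we consider $t\ge0$. Embeddings of a compact manifold form an open set in
the $C^1$ topology. If the assertion fails, there is therefore a first time
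$t_0\in(0,T]$ at which the immersion $X_{t_0}$ is not injective. Let $p\ne q$ and
$X_{t_0}(p)=X_{t_0}(q)=y$. The boundary is fixed and the interior is mapped into
the open ball. Hence $p$ and $q$ are interior points, and $\eta(y)>0$.

The two sheets are tangent at $y$, since a transverse intersection would also be
present slightly before $t_0$. So $N_{t_0}(q)=\pm N_{t_0}(p)$. The plus sign is
impossible: uniqueness for \eqref{ode} would give $X(p)=X(q)$. Thus
$N_{t_0}(q)=-N_{t_0}(p)$.

Take $N_{t_0}(p)$ as the vertical direction. For $t$ near $t_0$, write the sheets
near $p$ and $q$ as graphs of functions $u_t$ and $v_t$ over a fixed small disk
in the common tangent plane, with center $0$ corresponding to $y$. At the center,
\[
u_{t_0}=v_{t_0},\qquad \nabla u_{t_0}=\nabla v_{t_0}=0,\qquad
\partial_t(u_t-v_t)\big|_{t=t_0}=2\eta(y)>0 .
\]
Therefore $u_t(0)<v_t(0)$ for $t$ slightly less than $t_0$. For these $t$ the
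graphs are disjoint, so $u_t<v_t$ on the whole disk. In the limit,
$u_{t_0}-v_{t_0}$ has a maximum at $0$. At time $t_0$,
\[
H(p)=\Delta u_{t_0}(0),\qquad H(q)=-\Delta v_{t_0}(0),\qquad \sigma(p)+\sigma(q)=0 .
\]
Consequently $\phi(p)+\phi(q)=\Delta(u_{t_0}-v_{t_0})(0)\le0$. This contradicts
\eqref{phibound}.
\end{proof}

\begin{lemma}\label{sweep}
The map $(p,t)\mapsto X_t(p)$ is injective on $(M\cap B_{\sqrt a})\times(-T,T)$.
\end{lemma}

\begin{proof}
Each $X_t$ is transverse to $\partial B_{\sqrt a}$. Indeed, the pairs
$(y,\pm y/|y|)$ with $|y|^2=a$ are stationary points of \eqref{ode}, and none of
our solutions starts at such a pair. By Lemma~\ref{embed} and the isotopy
extension theorem, there is a smooth family of diffeomorphisms $\Psi_t$ of
$\overline B_{\sqrt a}$ with $\Psi_0=\mathrm{id}$ and $\Psi_t|_{M_a}=X_t$. By
continuity, $N_t$ points into $\Psi_t(\Omega\cap B_{\sqrt a})$ at interior points.

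Fix $y\in B_{\sqrt a}$, and put $\gamma(t)=\Psi_t^{-1}(y)$. If $\gamma(t)=p\in M$,
then differentiation of $\Psi_t(\gamma(t))=y$ gives
\[
d\Psi_t(\gamma'(t))=-\eta(y)N_t(p).
\]
Thus, whenever $\gamma$ meets $M$, it crosses transversally from $\Omega$ to the
other component. Between two such crossings it would have to enter $\Omega$
again, which is impossible. Hence there is at most one pair $(p,t)$ with
$X_t(p)=y$.
\end{proof}

\section{Main estimates}

\begin{proof}[Proof of Theorem~\ref{entropy}]
Let $a$, $K$ and $T$ be as in Section 3. The pullback of the Euclidean volume by
$(p,t)\mapsto X_t(p)$ is $\eta\,d\mu_t\,dt$. By Lemma~\ref{sweep} and \eqref{jac},
\begin{align*}
(2\pi)^{(n+1)/2}=\int_{\R^{n+1}}e^{-|y|^2/2}\,dy
&\ge\int_{-T}^T\int_{M_a}\eta(X_t)\,e^{-|X_t|^2/2}\,d\mu_t\,dt\\
&\ge\frac{e^{-7/6}}K\int_{M_a}\Bigl(1-\frac{|X|^2}a\Bigr)e^{-|X|^2/2}\,d\mu .
\end{align*}
The last integrand is negative on $M\setminus M_a$. Hence \eqref{moment} and
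\eqref{ent} give
\[
\int_{M_a}\Bigl(1-\frac{|X|^2}a\Bigr)e^{-|X|^2/2}\,d\mu
\ge\Bigl(1-\frac na\Bigr)\int_Me^{-|X|^2/2}\,d\mu
\ge\frac12(2\pi)^{n/2}\Ent(M).
\]
We conclude that
\[
\Ent(M)\le2\sqrt{2\pi}\,e^{7/6}K<17K .
\]
Now let $a\downarrow2n$ through admissible values. Since $M$ is proper,
$\max_{M_a}|h|$ tends to the maximum of $|h|$ on $M\cap\overline B_{\sqrt{2n}}$.
This proves the first assertion. The second follows from \eqref{gauss}.
\end{proof}

\begin{proposition}\label{limit}
Let $M_j\subset\R^{n+1}$ be properly embedded self-shrinkers such that
\begin{equation}\label{local}
\limsup_{j\to\infty}\ \sup_{M_j\cap B_r}S<\infty\qquad\text{for every }r>\sqrt n .
\end{equation}
Then $\sup_j\Ent(M_j)<\infty$. A subsequence converges locally smoothly, with
multiplicity one, to a properly embedded self-shrinker $M_\infty$, and along it
$\Ent(M_j)\to\Ent(M_\infty)$.
\end{proposition}

\begin{proof}
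The entropy bound follows from Theorem~\ref{entropy}. By \eqref{ent},
\begin{equation}\label{area}
\mu(M_j\cap B_r)\le Cr^n
\end{equation}
with $C$ independent of $j$ and $r$. By \eqref{local} and \eqref{area}, near any
point of $\R^{n+1}$ the hypersurface $M_j$ is a union of a bounded number of
graphs with uniform $C^2$ bounds. Elliptic regularity for \eqref{shrinker} bounds
their higher derivatives. A subsequence therefore converges locally smoothly,
with finite multiplicity. Limits of disjoint sheets are disjoint or coincide, by
the strong maximum principle. Thus the limit $M_\infty$ is a properly embedded
hypersurface satisfying \eqref{shrinker}. It is connected by the Frankel
property, so the multiplicity is constant. It contains a point
$y\in\overline B_{\sqrt n}$, since every $M_j$ meets this ball.

Suppose that the multiplicity is at least two. Then two disjoint sheets of $M_j$
converge smoothly to the same disk about $y$ in $M_\infty$. Apply Section 3 to
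$M_j$ with an admissible $a_j\in(2n,3n)$. By \eqref{local}, the corresponding
times $T_j$ have a positive lower bound. Choose $p_j\to y$ on the first sheet.
For large $j$, the curve $t\mapsto X_t(p_j)$ passes through $p_j$ in the normal
direction with speed at least $1/3$. By \eqref{ode}, its acceleration is bounded
independently of $j$. It must therefore meet the second sheet at some time
$t_j\ne0$, with $t_j\to0$. So $X_{t_j}(p_j)=X_0(q_j)$ for some
$q_j\in M_j\cap B_{\sqrt{a_j}}$, contrary to Lemma~\ref{sweep}.

Hence the multiplicity is one. By \eqref{area}, the Gaussian areas of
$M_j\setminus B_r$ tend to zero uniformly in $j$ as $r\to\infty$. Together with
\eqref{ent}, this gives the convergence of the entropy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{compact}]
By \eqref{gauss}, any sequence with $R\ge-c$ satisfies \eqref{local}.
Proposition~\ref{limit} applies, and the inequality $R\ge-c$ passes to the limit.
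\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{umbilic}}
We first prove a stronger form of case (i). At a zero of $H$ we have $R=-S$.
The next theorem says that $R$ needs to be almost nonnegative only at such points.

\begin{theorem}\label{gap}
For $n\ge2$ and $c\ge0$ there are $\varepsilon,\rho>0$, depending only on $n$
and $c$, with the following property. Let $M^n$ be a properly embedded
self-shrinker with $R\ge-c$ on $M\cap B_\rho$. If $R\ge-\varepsilon$ at every
zero of $H$ in $M\cap B_\rho$, then $M$ is standard.
\end{theorem}

\begin{lemma}\label{zero}
Suppose that none of the $M_j$ in Proposition~\ref{limit} is standard. Then
$M_\infty$ has a point at which $H=0$, $\nabla H\ne0$ and $R<0$.
\end{lemma}

\begin{proof}
We first show that $M_\infty$ is not standard. If it is a hyperplane, then
$\Ent(M_j)\to1$. By Theorem~\ref{Brakke}, $M_j$ is a hyperplane for large $j$,
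which is excluded.

If $M_\infty$ is $S^k(\sqrt k)\times\R^{n-k}$ with $1\le k\le n$, then it has
$H=\sqrt k$ and $|h|=1$. Let $\rho_0>\sqrt n$ be given by Theorem~\ref{CIM} for
$\Lambda=\sup_j\Ent(M_j)$ and $C=2$. The convergence has multiplicity one. So,
for large $j$, $M_j\cap B_{\rho_0}$ lies in a single graph with small $C^2$ norm
over the connected set $M_\infty\cap B_{\rho_0+1}$. For a suitable choice of
normal, $H>0$ and $|h|\le2$ there. Then $M_j$ is standard, which is again excluded.

By Theorem~\ref{CM}, $H$ changes sign on $M_\infty$. Choose a point of $\{H>0\}$
whose distance to $\{H=0\}$ is less than its injectivity radius. The largest
geodesic ball about this point contained in $\{H>0\}$ has a zero $p$ of $H$ on
its boundary. Since $\Lop H=(1-S)H$ and $H(p)=0$, the Hopf boundary lemma gives
$\nabla H(p)\ne0$. Now $\nabla H=hX^\top$ shows that $h(p)\ne0$. Hence
$R(p)=-S(p)<0$.
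\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Otherwise there are nonstandard $M_j$ satisfying the hypotheses with
$\varepsilon=1/j$ and $\rho=j$. By \eqref{gauss}, they satisfy \eqref{local}.
Pass to the subsequence of Proposition~\ref{limit}, and let $p\in M_\infty$ be
given by Lemma~\ref{zero}. Since $\nabla H(p)\ne0$, there are zeros $p_j\in M_j$
of the mean curvature with $p_j\to p$. Then $R(p)=\lim R(p_j)\ge0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to find constants for each of the two conditions separately. For
(i), apply Theorem~\ref{gap} with $c=1$ and take $\varepsilon\le1$.

If the assertion fails for (ii), there are nonstandard $M_j$ with
\begin{equation}\label{integral}
\int_{M_j\cap B_j}R_-^{n/2}\,d\mu\longrightarrow0 .
\end{equation}
We claim that \eqref{local} holds. If not, then for some $r$ and along a
subsequence,
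\[
Q_j=\max_{M_j\cap\overline B_r}(r-|X|)\,|h|\longrightarrow\infty .
\]
Let the maximum be attained at $p_j$, and put $\kappa_j=|h|(p_j)\to\infty$. The
hypersurface $\kappa_j(M_j-p_j)$ has $|h|=1$ at the origin and $|h|\le2$ in
$B_{Q_j/2}$. Its position vector $Y$ satisfies
\[
H+\bigl\langle\kappa_j^{-1}p_j+\kappa_j^{-2}Y,N\bigr\rangle=0 .
\]
The sheet through the origin is a graph over a disk of fixed radius. By elliptic
estimates, a subsequence of these graphs converges smoothly on a smaller disk to
a minimal graph with $R=-S=-1$ at the origin. The integral of $R_-^{n/2}$ is
invariant under scaling, so this contradicts \eqref{integral}. The claim follows.

Proposition~\ref{limit} now gives a limit $M_\infty$. By \eqref{integral}, it has
$R\ge0$ everywhere. This contradicts Lemma~\ref{zero}.
\end{proof}

We turn to immersed self-shrinkers with constant $S$. The contraction $J$ below
also appears in the weighted fourth-order identity which Guan and Zhao \cite{GZ}
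use in dimension three. At an umbilic point it can be read off from a Taylor
expansion, in any dimension.

\begin{proof}[Proof of Theorem~\ref{umbilic}]
Let $h=\lambda I$ at $p$, so that $S=n\lambda^2$ and $\lambda H(p)=S$. If
$\lambda=0$, then $h\equiv0$, and the image lies in a hyperplane through the
origin. Assume $\lambda\ne0$. By \eqref{constS}, $S\ge1$. Since $S$ is constant,
\begin{equation}\label{square}
|h-\lambda I|^2=2S-2\lambda H\qquad\text{on }M .
\end{equation}
The left side has a minimum at $p$. Hence $\nabla H(p)=0$, and \eqref{basic}
gives $X^\top(p)=0$.

Consider a geodesic from $p$ with unit velocity $v$ and arclength $s$, and work
in a parallel frame along it. Write $x=X^\top$, and put
$P(v)=\sum h_{ijk}(p)v_iv_jv_k$. By \eqref{basic}, $x'=v-Hhv$ and
$H'=\langle hv,x\rangle$. At $s=0$ we have $x=0$ and $H'=0$, and therefore
\[
x'=(1-S)v,\qquad x''=-Hh'v,\qquad H''=\lambda(1-S),
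\]
\[
H'''=2\langle h'v,x'\rangle+\langle hv,x''\rangle=(2-3S)P(v).
\]
On the other hand,
\[
|h-\lambda I|^2=s^2|h'(0)|^2+s^3\langle h'(0),h''(0)\rangle+O(s^4).
\]
Comparing the coefficients of $s^2$ and $s^3$ in \eqref{square}, we obtain at $p$
\begin{equation}\label{taylor}
\sum_{i,j}h_{ijk}h_{ijl}=\lambda^2(S-1)\delta_{kl},\qquad
\sum_{i,j,k,l,m}h_{ijm}h_{ijkl}v_kv_lv_m=\lambda\Bigl(S-\frac23\Bigr)P(v).
\end{equation}
The second equation is an identity of cubic forms, so we may contract it with
the symmetric tensor $h_{klm}$. With $Q_{ijkl}=\sum_mh_{ijm}h_{klm}$, this gives
\[
J:=\sum_{i,j,k,l}h_{ijkl}Q_{ijkl}=\lambda\Bigl(S-\frac23\Bigr)S(S-1).
\]
The first equation in \eqref{taylor} gives
\[
|Q|^2=\sum_{k,l}\Bigl(\sum_{i,j}h_{ijk}h_{ijl}\Bigr)^2
=n\lambda^4(S-1)^2=\lambda^2S(S-1)^2 .
\]
At $p$ we have $A=B\ge0$, so \eqref{constS} yields
$\sum h_{ijkl}^2\le S(S-1)(S-2)$. By the Cauchy--Schwarz inequality,
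\[
\lambda^2\Bigl(S-\frac23\Bigr)^2S^2(S-1)^2=J^2\le\lambda^2S^2(S-1)^3(S-2).
\]
If $S>1$, this says that $(S-\frac23)^2\le(S-1)(S-2)$, that is, $S\le14/15$.
This is a contradiction, and hence $S=1$.

By \eqref{constS}, $h$ is parallel, so $h=\lambda I$ everywhere and
$\lambda^2=1/n$. Then $\lambda X^\top=\nabla H=0$ and $|X|^2=H^2=n$. Thus the
image lies in $S^n(\sqrt n)$.
\end{proof}

\end{document}
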